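\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\rP}{\mathrm P}
\newcommand{\rD}{\mathrm D}
\newcommand{\rR}{\mathrm R}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Sharp Regularity Thresholds for Quasilinear Wave Equations of Kirchhoff Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the sharp thresholds for local existence and for uniqueness for wave equations of Kirchhoff type with data in $H^{1+s}\times H^s$. Martinez proved a quintic energy estimate at $s=1/4$ for data of small energy. We remove the smallness and deduce local existence for all data when $s\ge1/4$. For the classical Kirchhoff equation this is optimal: when $0<s<1/4$, generic data have no local solution. We then show that uniqueness fails for every $s<1/2$, so the known well-posedness in $H^{3/2}\times H^{1/2}$ cannot be improved. Uniqueness fails in this way for every smooth nonlinearity outside the Pohozaev family. For that family we prove that energy-conserving solutions are unique in the energy space, which gives well-posedness for all $s\ge0$.
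\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider real solutions of the Cauchy problem
\begin{equation}\label{eq:K}
\begin{cases}u''=(1+N(\norm{\nabla u}_{L^2}^2))\Delta u\qquad\text{in }\mathbb R_t\times\mathbb R^n_x,\\
(u,u')(0)=(u_0,u_1)\in\HH^s:=H^{1+s}\times H^s.\end{cases}
\end{equation}
Here $N$ is a $C^2$ function on an interval $[0,b)$, $0<b\le\infty$, with $N(0)=0$ and $1+N>0$. We put
$$\sigma=\norm{\nabla u}_{L^2}^2,\qquad m=1+N,\qquad p=m^{-1/2}.$$
A \emph{solution} is a distributional solution with $(u,u')\in C([0,T],\HH^0)$ and $\sigma<b$. Data are always assumed to satisfy $\sigma<b$. The energy is $H=\norm{u'}_{L^2}^2+\int_0^\sigma m$.

The equation makes sense for all $s\ge0$, but local well-posedness has been known only for $s\ge1/2$. Our purpose is to settle what happens in between. In the model case $N(\sigma)=A\sigma$, $A\ne0$, which includes Kirchhoff's original equation, the answer is as follows.
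\begin{center}
\begin{tabular}{c|c|c}
&local existence in $\HH^s$&uniqueness in $\HH^s$\\\hline
$0<s<1/4$&fails for generic data&fails\\
$1/4\le s<1/2$&holds&fails\\
$s\ge1/2$&holds \cite{AP}&holds \cite{AP}
\end{tabular}
\end{center}

\subsection{Related Work}
Local well-posedness for $s\ge1/2$ goes back to \cite{AG,AP}. This is the regularity at which $\sigma'$ is bounded. Below it, Ghisi and Gobbino \cite{GGgap} constructed global solutions for very lacunary data in the energy space.

The closest work is that of Martinez \cite{M}. With the modified energy method of \cite{HITW} he proved a quintic energy estimate, controlled by the $\dot H^{5/4}\times\dot H^{1/4}$ norm, for solutions that are small in $\dot H^1\times L^2$. He deduced a lifespan of order $\epsilon^{-4}$, and the existence of weak solutions for compactly supported $\HH^{1/4}$ data of small energy. He presented these results as steps towards small data well-posedness in $\HH^{1/4}$, and observed that his method does not apply to the linearized equation. Theorem \ref{thm:nonunique} below shows that this well-posedness is false.

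On the torus the lifespan $\epsilon^{-4}$ is due to Baldi and Haus \cite{BH1}. In \cite{BH2} they asked whether the quintic resonances can carry energy from low to high frequencies. Small chaotic exchanges of energy were constructed in \cite{BGGH}. Ghisi and Gobbino \cite{GGblow} have announced blow-up for a specially designed nonlinearity with an external force.

Pohozaev \cite{Po} found an extra conservation law when $p$ is affine. This case is now known to be integrable \cite{BM,BHMP,CKV}. For it, Campos, Killip and Vi\c san \cite{CKV} proved global well-posedness for $s\ge1/2$ and global existence in the energy space. They left uniqueness open, as the only obstacle to well-posedness there.

\subsection{Results and Heuristics}
Our first result is the main theorem of \cite{M} without any smallness assumption. We write $\dot\HH^s=\dot H^{1+s}\times\dot H^s$.

\begin{theorem}\label{thm:energy}
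Let $s\ge0$, $\bar\sigma<b$ and $\epsilon>0$. There is a modified energy $E^s$ such that every solution in $C([0,T],\HH^{\max(s,1/4)})$ with $\sigma\le\bar\sigma$ and $\norm{(u,u')}_{\dot\HH^{1/4}}\le\epsilon$ on $[0,T]$ satisfies
$$E^s\sim\norm{(u,u')}_{\dot\HH^s}^2,\qquad|\partial_tE^s|\lesssim\epsilon^4E^s.$$
If $s\ge1/4$, all data in $\HH^s$ with $\norm{\nabla u_0}_{L^2}^2\le\bar\sigma$ and $\norm{(u_0,u_1)}_{\dot\HH^{1/4}}\le\epsilon$ have a solution in $C([0,T],\HH^s)$ with $T\sim\epsilon^{-4}$. The constants depend only on $N$, $\bar\sigma$ and $s$.
\end{theorem}

Neither the exponent $1/4$ nor the time scale $\epsilon^{-4}$ of these bounds can be improved. Let $\mathcal U$ be the open set of data such that $p_\sigma p_{\sigma\sigma}\neq0$ at $\norm{\nabla u_0}_{L^2}^2$. It is nonempty unless $p$ is affine, and in the model case it contains all data.

\begin{theorem}\label{thm:inflation}
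Let $N$ be smooth.
\begin{enumerate}
\item[(a)] Let $0<s<1/4$ and $M>1$. Smooth data whose solution has $\HH^s$ norm larger than $M$ at some time $t<1/M$ are dense in $\mathcal U\cap\HH^s$.
\item[(b)] Let $0<s<1/4$. The data which have a solution in $L^\infty([0,T],\HH^s)$ for some $T>0$ form a meager subset of $\mathcal U\cap\HH^s$.
\item[(c)] Let $0\in\mathcal U$, $s>0$ and $M>1$. There is $C$ such that for all small $\epsilon$ there are data with Fourier support in $1/2\le|\xi|\le C$ and $\HH^s$ norm at most $\epsilon$, whose solution has $\HH^s$ norm at least $M\epsilon$ at some time $t\le C\epsilon^{-4}$.
\end{enumerate}
\end{theorem}

The threshold for uniqueness is higher.

\begin{theorem}\label{thm:nonunique}
Suppose that $N$ is smooth and $p$ is not affine. Then there are $T>0$ and two solutions
$$(u,u'),\ (\tilde u,\tilde u')\in\bigcap_{s<1/2}C([0,T],\HH^s)$$
with the same initial data which differ on every interval $[0,t]$, $t>0$. Both conserve energy, and both are limits of smooth solutions in all of these spaces. If $p$ is not affine on any neighborhood of $0$, the data can be taken arbitrarily small in any given $\HH^s$, $s<1/2$.
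\end{theorem}

The exception in Theorem \ref{thm:nonunique} is necessary.

\begin{theorem}\label{thm:pohozaev}
Suppose that $p$ is affine. Then two energy-conserving solutions with the same data coincide, and in the class of such solutions \eqref{eq:K} is locally well-posed in $\HH^s$ for every $s\ge0$. Every solution in $C([0,T],\HH^{1/4})$ conserves energy.
\end{theorem}

Thus, for smooth $N$ and $0\le s<1/2$, \emph{the problem is locally well-posed in $\HH^s$ if and only if $p$ is affine}. Together with the bounds of \cite{CKV}, Theorem \ref{thm:pohozaev} also gives global well-posedness of the Pohozaev equation in the energy space.

Three questions remain open here. When $p$ is not affine, we do not decide existence at the endpoint $s=0$, although uniqueness fails there. We do not decide whether smooth solutions are global. Finally, we do not know whether energy conservation can be dropped from Theorem \ref{thm:pohozaev} when $s<1/4$.

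Theorems \ref{thm:energy} and \ref{thm:pohozaev} hold with the same proofs for any nonnegative self-adjoint operator in place of $-\Delta$. Theorem \ref{thm:inflation}(a),(b) and Theorem \ref{thm:nonunique} can be proved with integer frequencies only, so they also hold on the torus and for the string with fixed ends.

The two thresholds have a simple origin. A wave of energy $\delta$ at frequency $\lambda$ modulates the wave speed with amplitude $\delta$ and frequency $2\lambda$. The cubic terms therefore act at the rate $\lambda\delta$ and the quintic terms at the rate $\lambda\delta^2$. In $\HH^s$ we have $\delta\lesssim\lambda^{-2s}$, so these rates are bounded for $s\ge1/2$ and $s\ge1/4$ respectively.

The cubic terms do not move energy far in frequency, and this is the content of Theorem \ref{thm:energy}. The quintic resonance $\lambda+\lambda=2\lambda$ does, but it is normally detuned by the larger cubic frequency shift. To prove Theorem \ref{thm:inflation} we store the energy in pairs of nearby modes which oscillate in quadrature. To leading order, the frequency of such a pair does not depend on its energy, so the resonance persists. The strategy of a finite resonant cascade is modeled on \cite{CKSTT}.

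The cubic terms do create exponential instability, by parametric resonance. This effect is classical for linear equations \cite{CDS} and for simple modes of the Kirchhoff equation \cite{CW,GGunst}. To prove Theorem \ref{thm:nonunique} we use a sequence of blocks of three modes. A \emph{pump} creates an instability interval. A very small \emph{detector} lies in that interval and is tuned to decay. A \emph{reference} mode beats against the pump at the frequency of the preceding block. If one detector grows, it changes the beat, and this pushes the preceding detector off its decaying direction. The growth rates tend to infinity, so a disturbance can arrive from infinite frequency in arbitrarily short time. The coupling between blocks is a multiple of $p_{\sigma\sigma}$. Non-uniqueness caused by instability at arbitrarily small scales is familiar from fluid models \cite{V,Pa}.

\subsection{Outline}
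Section \ref{sec:energy} constructs the modified energy. Section \ref{sec:wp} deduces local existence and proves Theorem \ref{thm:pohozaev}. Theorems \ref{thm:inflation} and \ref{thm:nonunique} are proved in Sections \ref{sec:inflation} and \ref{sec:nonunique}. Two computations are left to the appendix, Section \ref{sec:app}.

\subsection{Notation}
A prime on a function of time denotes $d/dt$, and a dot denotes the derivative in a second time variable $\tau$. We put $\kappa=p_\sigma$. The real and imaginary parts of the Fourier coefficients of $u$ are called \emph{modes}. They are denoted by $u_j$, with frequencies $\lambda_j=|\xi|$, so that $\sigma=\int\lambda_j^2u_j^2\,dj$. We write $\sigma_{\le\nu}$ for the part of this integral with $\lambda_j\le\nu$.

Data with compact Fourier support are called \emph{band-limited}. Each mode solves a linear ODE, so any solution with such data is band-limited. For these data \eqref{eq:K} is an ODE in a Hilbert space, whose unique solution conserves energy and continues as long as $\sigma$ stays in a compact subset of $[0,b)$.

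\section{The Modified Energy}\label{sec:energy}

\subsection{Polar Coordinates}
We will often regard some modes as acting on the others through a force $g(t)$. So consider a band-limited family of modes with
\begin{equation}\label{eq:forced}
u_j''+(m(\sigma)+g(t))\lambda_j^2u_j=0,\qquad\sigma=\int\lambda_j^2u_j^2\,dj.
\end{equation}
With $p=p(\sigma)$, define
\begin{equation}\label{eq:polar}
d\tau=\frac{dt}p,\qquad z_j=\lambda_j^{3/2}p^{-1/2}u_j+i\lambda_j^{1/2}p^{1/2}u_j'=\sqrt{I_j}\,e^{-i\vartheta_j/2}.
\end{equation}
The energy density is $e_j=I_j/\lambda_j=p^{-1}\lambda_j^2u_j^2+pu_j'^2$, and
$$\lambda_j^2u_j^2=\tfrac12pe_j(1+\cos\vartheta_j),\qquad Y:=\int I_j\sin\vartheta_j\,dj=-\sigma'.$$
Differentiating gives $\dot z_j=-i\lambda_jz_j+\frac12\kappa Y\bar z_j-i\lambda_jp^2g\Re z_j$. Dividing by $z_j$, we find
\begin{equation}\label{eq:system}
\begin{aligned}
\dot I_j/I_j&=\kappa Y\cos\vartheta_j+\lambda_jp^2g\sin\vartheta_j,\\
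\dot\vartheta_j&=2\lambda_j-\kappa Y\sin\vartheta_j+\lambda_jp^2g(1+\cos\vartheta_j),\qquad\dot\sigma=-pY.
\end{aligned}
\end{equation}
When $g=0$, the identity $(\cos a+\cos c)(1-\cos(a+c))=(\sin a+\sin c)\sin(a+c)$ gives
\begin{equation}\label{eq:key}
\frac d{d\tau}\Big[I_jI_l\big(1-\cos(\vartheta_j\pm\vartheta_l)\big)\Big]=2(\lambda_j\pm\lambda_l)I_jI_l\sin(\vartheta_j\pm\vartheta_l).
\end{equation}
This has no nonlinear remainder, so a single correction to the energy will suffice.

\subsection{The Correction}
A \emph{weight of order $\ell$} is a locally Lipschitz function $\phi>0$ on $(0,\infty)$, bounded near $0$, with $|\lambda\,d\phi/d\lambda|\le\ell\phi$. Put
$$E_\phi=\int\phi(\lambda_j)e_j\,dj,\qquad E_*=\int\lambda_j^{1/2}e_j\,dj,\qquad\TT_\Lambda=\int\min(1,\lambda_j/\Lambda)e_j\,dj\le\Lambda^{-1/2}E_*.$$
With $w_j=\phi(\lambda_j)/\lambda_j$ and $\nu_{jl}=\max(\lambda_j,\lambda_l)$, define
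$$Q_{jl}=\frac{I_jI_l}8\Big[\frac{w_j+w_l}{\lambda_j+\lambda_l}\big(1-\cos(\vartheta_j+\vartheta_l)\big)-\frac{w_j-w_l}{\lambda_j-\lambda_l}\big(1-\cos(\vartheta_j-\vartheta_l)\big)\Big],$$
where the second quotient is $0$ if $\lambda_j=\lambda_l$. The modified energy is
$$\tilde E_{\phi,\Lambda}=E_\phi-\iint_{\nu_{jl}>\Lambda}\kappa(\sigma_{\le\nu_{jl}})\,Q_{jl}\,dj\,dl.$$
The truncation of the argument of $\kappa$ follows \cite{M}. Leaving the frequencies below $\Lambda$ uncorrected is what removes the smallness assumption.

\begin{proposition}\label{prop:energy}
For a band-limited solution with $\sigma\le\bar\sigma$ and a weight of order $\ell$,
$$|\tilde E_{\phi,\Lambda}-E_\phi|\lesssim_\ell\TT_\Lambda E_\phi,\qquad|\partial_t\tilde E_{\phi,\Lambda}|\lesssim_\ell\big(\Lambda\TT_\Lambda+\norm{\kappa_\sigma}_{L^\infty(0,\bar\sigma)}E_*^2\big)E_\phi.$$
\end{proposition}

\begin{proof}
By \eqref{eq:system}, $\dot E_\phi=\kappa\iint w_jI_jI_l\cos\vartheta_j\sin\vartheta_l$. Symmetrizing in $j,l$ and using \eqref{eq:key}, we get $\dot E_\phi=\kappa\iint\dot Q_{jl}$. Write $\nu=\nu_{jl}$. The condition on $\phi$ gives $|w_j-w_l|\lesssim(w_j+w_l)|\lambda_j-\lambda_l|/\nu$, and hence
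\begin{equation}\label{eq:Q}
\nu|Q_{jl}|+|\dot Q_{jl}|\lesssim\big(\phi(\lambda_j)\lambda_l+\phi(\lambda_l)\lambda_j\big)e_je_l.
\end{equation}
If $\nu>\Lambda$ then $\lambda_l/\nu\le\min(1,\lambda_l/\Lambda)$, which proves the first bound. Next, with $\kappa_\nu=\kappa(\sigma_{\le\nu})$,
$$\frac d{d\tau}\tilde E_{\phi,\Lambda}=\iint_{\nu\le\Lambda}\kappa\dot Q_{jl}+\iint_{\nu>\Lambda}\big[(\kappa-\kappa_\nu)\dot Q_{jl}-\dot\kappa_\nu Q_{jl}\big].$$
The first integral is $O(\Lambda\TT_\Lambda E_\phi)$ by \eqref{eq:Q}. For the second we use \eqref{eq:Q}, the bound
$$|\kappa-\kappa_\nu|+\nu^{-1}|\dot\kappa_\nu|\lesssim\norm{\kappa_\sigma}_{L^\infty}\nu^{-1/2}E_*,$$
and $\lambda_l\nu^{-1/2}\le\lambda_l^{1/2}$.
\end{proof}

\begin{proof}[Proof of the energy estimate in Theorem \ref{thm:energy}]
Take $E^s=\tilde E_{\phi,\Lambda}$ with $\phi=\lambda^{2s}$ and $\Lambda=C\epsilon^4$. For large $C$ the quantity $\TT_\Lambda$ is small, and $\Lambda\TT_\Lambda\lesssim\epsilon^4$. So Proposition \ref{prop:energy} gives the result for band-limited solutions.

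For a general solution, the modes with $\lambda_j\le\nu$ satisfy \eqref{eq:forced} with $g=m(\sigma)-m(\sigma_{\le\nu})$. This is $o(\nu^{-1/2})$ uniformly in time, by continuity in $\HH^{1/4}$. Use the weight $\phi_M=\lambda^{2s}\min(1,M/\lambda)^{2s+1}$, whose order does not depend on $M$. By \eqref{eq:system} and the proof of \eqref{eq:Q}, the force adds to the derivative of the modified energy at most
$$C|g|\Big(\int\lambda_j\phi_M(\lambda_j)e_j\,dj+E_{\phi_M}\nu^{1/2}E_*\Big),$$
which tends to $0$ as $\nu\to\infty$. Integrate in time, let $\nu\to\infty$, and then let $M\to\infty$ by dominated convergence.
\end{proof}

\section{Implications to Well-Posedness}\label{sec:wp}

\subsection{Local Existence}

\begin{proposition}\label{prop:apriori}
Let $\sigma_0<\bar\sigma<b$, and consider band-limited data with $\sigma(0)\le\sigma_0$.
\begin{enumerate}
\item[(a)] If the $\dot\HH^{1/4}$ norm of the data is at most $\epsilon$, the solution exists with $\sigma\le\bar\sigma$ up to a time $T\sim\epsilon^{-4}$. On $[0,T]$ we have $|\sigma(t)-\sigma(t')|\lesssim\epsilon^2|t-t'|^{1/2}$, and $E_\phi(t)\lesssim_\ell E_\phi(0)$ for all weights of any order $\ell$.
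\item[(b)] If $p$ is affine and $\TT_\Lambda(0)$ is small enough, depending on $\ell$, then $\sigma\le\bar\sigma$ and $E_\phi(t)\lesssim_\ell E_\phi(0)$ on $[0,1/\Lambda]$ for all weights of order $\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
Splitting $\sigma$ at the frequency $\nu=|t-t'|^{-1}$ gives
\begin{equation}\label{eq:holder}
|\sigma(t)-\sigma(t')|\lesssim\sup_{[t,t']}\TT_\nu.
\end{equation}
For (a), make the bootstrap assumptions $\sigma\le\bar\sigma$ and $E_*\le C_0\epsilon^2$. Proposition \ref{prop:energy}, with $\phi=\lambda^{1/2}$ and $\Lambda$ a large multiple of $\epsilon^4$, improves the second assumption on $[0,c\epsilon^{-4}]$. Then \eqref{eq:holder} improves the first. For a general weight, apply Proposition \ref{prop:energy} with $\Lambda=C_\ell\epsilon^4$ and Gronwall's inequality on the same interval.

For (b) we have $\kappa_\sigma=0$. Run the same bootstrap with $\TT_\Lambda$ in place of $E_*$, noting that $\min(1,\lambda/\Lambda)$ is a weight of order $1$.
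\end{proof}

\begin{lemma}\label{lem:compact}
Consider a sequence of solutions on $[0,T]$ with $\sigma\le\bar\sigma<b$ whose data converge in $\HH^s$. Suppose that the $\HH^s$ norm of the part with $|\xi|>\nu$ tends to $0$ as $\nu\to\infty$, uniformly in time and along the sequence. Then a subsequence converges in $C([0,T],\HH^s)$ to a solution.
\end{lemma}

\begin{proof}
The part with $|\xi|\le\nu$ solves a linear ODE with bounded coefficients, so the functions $\sigma_{\le\nu}$ are uniformly Lipschitz. By the assumption on the tails, the functions $\sigma$ are equicontinuous, and a subsequence converges uniformly. The linear ODE then gives convergence of the part with $|\xi|\le\nu$ for each $\nu$, and the tails are uniformly small.
\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{thm:energy}]
For any precompact set of data in $\HH^s$ there is a weight of order $2s+1$ such that $\phi/(1+\lambda)^{2s}\to\infty$ as $\lambda\to\infty$ and $E_\phi$ is bounded on the set. Apply this to the frequency truncations of the data. Proposition \ref{prop:apriori}(a) then supplies the hypotheses of Lemma \ref{lem:compact}.
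\end{proof}

\subsection{The Pohozaev Case}
We use the local uniqueness theorem of Langer and Woracek \cite{LW} for canonical systems. For the Hamiltonians $\operatorname{diag}(m_i,1)$ and imaginary spectral parameter, it gives the following statement.

\begin{proposition}[\cite{LW}]\label{prop:LW}
Let $m_1,m_2$ be positive continuous functions on $[0,\infty)$ which are constant for large $t$. For $k>0$ let $\psi_i$ be the decaying solution of $\psi''=k^2m_i\psi$ with $\psi_i(0)=1$. If $\psi_1'(0)-\psi_2'(0)=O(e^{-ak})$ as $k\to\infty$ for some $a>0$, then $m_1=m_2$ on a neighborhood of $0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:pohozaev}]
Here $p=1+\kappa\sigma$ with $\kappa$ constant. Let $H_\nu$ be the energy of the modes with $\lambda_j\le\nu$, and put $p_\nu=p(\sigma_{\le\nu})$. Then $H_\nu'=(p_\nu^{-2}-m)\sigma_{\le\nu}'$, where $m=m(\sigma(t))$. For a solution in $C([0,T],\HH^{1/4})$ this is $o(\nu^{-1/2})O(\nu^{1/2})$, so $H$ is conserved.

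Now let $u$ be any energy-conserving solution, and let $w$ solve $w''=k^2mw$. Put $W_j=u_jw'-u_j'w$ and
$$F=w'^2-\frac{k^2w^2}p+\kappa k^2\int\frac{\lambda_j^2W_j^2}{\lambda_j^2+k^2}\,dj.$$
This is an analogue, for the test function $w$, of the conserved quantities in \cite{CKV,BHMP}. Define $F_\nu$ in the same way, with $p_\nu$ and the modes $\lambda_j\le\nu$. Since $W_j'=(\lambda_j^2+k^2)mu_jw$, we have
$$F_\nu'=2k^2ww'(mp_\nu-p_\nu^{-1})+\kappa k^2w^2H_\nu'.$$
As $\nu\to\infty$, $p_\nu\to p$ and $H_\nu\to H$ uniformly. Integrating the last term by parts, we conclude that $F$ is constant.

Write $F=Aw'^2+2Bww'-Cw^2$. As $k\to\infty$, $A\to p$ and $C/k^2\to1/p$ uniformly on $[0,T]$, by Dini's theorem. So $A,C>0$ for large $k$. Choose $w(0)=1$, and let $w'(0)$ be the negative root of $F(0)=0$. \emph{This number depends only on $k$ and the initial data.} Since $F\equiv0$, neither $w$ nor $w'$ can vanish, and therefore $0<w\le1$ on $[0,T]$.

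Extend $m$ by a constant to $t>T$. The decaying solution $\psi$ also satisfies $0<\psi\le1$. The difference $w-\psi$ vanishes at $0$, so by Sturm comparison
$$1\ge|w(T)-\psi(T)|\ge|w'(0)-\psi'(0)|\frac{\sinh(ckT)}{ck},\qquad c^2=\min m.$$
Thus the data determine $\psi'(0)$ up to an exponentially small error. By Proposition \ref{prop:LW}, two energy-conserving solutions with the same data have the same coefficient $m$ for a short time, and so they coincide for a short time. Restarting at the last time of agreement proves uniqueness.

Existence follows from Proposition \ref{prop:apriori}(b) and Lemma \ref{lem:compact} as before, on a time interval which is locally uniform in the data. The solutions conserve energy and inherit the weighted bounds. For a convergent sequence of data one weight serves for the whole sequence, so Lemma \ref{lem:compact} and uniqueness give continuous dependence.
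\end{proof}

For $p=1\pm\sigma$ on its full domain, \cite[Theorem 1.2]{CKV} states that a set of smooth data with bounded $\HH^s$ norm, bounded energy and uniformly small tails keeps these properties on every bounded time interval. Using this in place of Proposition \ref{prop:apriori}(b) gives global well-posedness.

\section{Norm Inflation}\label{sec:inflation}

In this section $N$ is smooth, and is extended smoothly to slightly negative $\sigma$. Theorem \ref{thm:inflation} rests on the following transfer of energy across $K$ dyadic scales.

\begin{proposition}\label{prop:cascade}
Let $s>0$ and $K\ge2$, and let $V\in\mathcal U$ be band-limited data. Put $S=4^{K(s+1)}$. Let $\Lambda=\Lambda(\epsilon)$ satisfy $\Lambda\epsilon^2\to\infty$ as $\epsilon\to0$; if $V=0$, any $\Lambda>0$ is allowed. Then for small $\epsilon$ there are data $U$ with Fourier support in $\Lambda/2\le|\xi|\le2^K\Lambda$, and a time $t_1\le C_K(\Lambda\epsilon^2)^{-1}$, such that the solution with data $V+U$ exists on $[0,t_1]$ and
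$$\norm U_{\dot\HH^s}^2\sim S\epsilon\Lambda^{2s},\qquad\norm{(u,u')(t_1)}_{\dot\HH^s}^2\gtrsim4^{Ks}S\epsilon\Lambda^{2s}.$$
The implicit constants do not depend on $K$ or $\epsilon$.
\end{proposition}

\begin{proof}
Let $\sigma_*$ be the value of $\sigma$ for $V$, and let $\kappa_*=\kappa(\sigma_*)$. We add to $V$ the $2K$ discrete modes with frequencies
$$\lambda_k^\pm=\Lambda\epsilon\Big(\frac{2^{k-1}}\epsilon+\frac{\epsilon\omega_k}2\pm\frac{\kappa_*}4\Big),\qquad1\le k\le K,$$
where the constants $\omega_k$ are chosen below. On $\mathbb R^n$ each of these modes is finally replaced by a real function with Fourier support in a thin shell around $|\xi|=\lambda_k^\pm$. For fixed $\epsilon$ this is an arbitrarily small perturbation of an ODE on a fixed time interval, so it suffices to treat the discrete modes.

\emph{Step 1: The equations.} Divide all $\lambda_j$ and $I_j$ by $\Lambda\epsilon$, and multiply $\tau$ by $\Lambda\epsilon$. This preserves \eqref{eq:system}, in which now $g=0$. We work on an interval $0\le\tau\le T/\epsilon$ with $T$ fixed. The modes of $V$ contribute to $Y$ a term $\epsilon\upsilon(\tau)$, with $\upsilon=o(1)$ and $\dot\upsilon=o(\epsilon)$. Put
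$$S_k=I_k^++I_k^-,\quad D_k=I_k^+-I_k^-,\quad\vartheta_k^+=\Theta_k+\psi_k,\quad\vartheta_k^-=\Theta_k-\psi_k+\pi,$$
and $\Theta_k=2^k\tau/\epsilon+\theta_k$. Define real $C_k,Y_k$ by
$$C_k+iY_k=e^{i\Theta_k}(D_k\cos\psi_k+iS_k\sin\psi_k).$$
Then $Y=\sum Y_k+\epsilon\upsilon$, $\dot\sigma=-pY$, and
\begin{equation}\label{eq:pairs}
\begin{aligned}
\dot S_k&=\kappa YC_k,&\dot D_k&=\kappa Y(S_k\cos\Theta_k\cos\psi_k-D_k\sin\Theta_k\sin\psi_k),\\
\dot\theta_k&=\epsilon\omega_k-\kappa Y\cos\Theta_k\sin\psi_k,\quad&\dot\psi_k&=\tfrac12\kappa_*-\kappa Y\sin\Theta_k\cos\psi_k.
\end{aligned}
\end{equation}
For $\xi=(\sigma,S_k,\theta_k,D_k,\psi_k)$ this has the form $\dot\xi=f(\xi,\tau/\epsilon)+\epsilon h(\xi,\upsilon,\tau/\epsilon)$, with $f,h$ smooth and $2\pi$-periodic in the last variable.

Let $\av\cdot$ be the mean in that variable, and let $\partial^{-1}$ denote the mean-zero primitive of the mean-zero part. Put $w=\partial^{-1}f$. The usual second order averaging substitution $\xi\mapsto\xi+\epsilon w+\epsilon^2w_2$ gives, on compact sets,
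\begin{equation}\label{eq:averaged}
\dot\xi=f_0(\xi)+\epsilon f_1(\xi,\upsilon)+O(\epsilon^2),\qquad f_0=\av f,\quad f_1=\av{\partial_\xi f\,w+h}.
\end{equation}
It changes $\xi$ by $O(\epsilon)$, and we keep the same names for the variables. The field $f_0$ is given by $\dot\sigma=\dot S_k=0$ and
$$\dot\theta_k=-\frac\kappa2S_k\sin^2\psi_k,\quad\dot D_k=\frac\kappa2(S_k^2-D_k^2)\sin\psi_k\cos\psi_k,\quad\dot\psi_k=\frac{\kappa_*}2-\frac\kappa2D_k\cos^2\psi_k.$$

\emph{Step 2: A stable manifold of equilibria.} Put $D_*=\kappa_*/\kappa(\sigma)$, $x=(\sigma,S_k,\theta_k)$ and $y=(D_k-D_*,\psi_k)$. We work where $\sigma$ is close to $\sigma_*$, $y$ is small, and the $S_k$ are bounded and at least $3/2$. There
$$f_0^x=O(|y|^2),\qquad f_0^y=M(x)y+O(|y|^2),$$
with $M(x)$ invertible. Direct differentiation shows that $f_0$ conserves
$$\mathcal L(x,y)=\sum_k(D_k-D_*)^2+(S_k^2-D_k^2)\sin^2\psi_k\sim|y|^2.$$
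Set $\eta=y+\epsilon M(x)^{-1}f_1^y(x,0,\upsilon)$. Then \eqref{eq:averaged} gives
$$\dot\eta=f_0^y(x,\eta)+O(\epsilon|\eta|+\epsilon^2),\qquad\dot x=f_0^x(x,\eta)+O(\epsilon).$$
Since $\partial_x\mathcal L=O(|\eta|^2)$ at $(x,\eta)$, we get $\frac d{d\tau}\mathcal L(x,\eta)=O(\epsilon\mathcal L+\epsilon^3)$. So if $y(0)=O(\epsilon)$, then $y=O(\epsilon)$ for $\tau\le T/\epsilon$, as long as $x$ stays in the region above. In that case
\begin{equation}\label{eq:slow}
\dot x=\epsilon f_1^x(x,0,\upsilon)+O(\epsilon^2).
\end{equation}

\emph{Step 3: The drift.} We show in Subsection \ref{app:drift} that at $y=0$,
\begin{equation}\label{eq:drift}
f_1^{\theta_k}=\omega_k-c_k(\sigma),\qquad f_1^{S_k}=-\frac{p\kappa_\sigma D_*^3}{2^{k+1}}\Big(\sin\chi_{k-1}-\frac14\sin\chi_k\Big).
\end{equation}
Here $c_k$ is a smooth function of $\sigma$ alone, $\chi_k=\theta_{k+1}-2\theta_k$ for $1\le k<K$, and $\chi_0=\chi_K=0$. Choose $\omega_k=c_k(\sigma_*)$. Define $U$ by \eqref{eq:polar}, with $p=p(\sigma_*)$ and
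$$D_k=1,\quad\psi_k=0,\quad S_1=S,\quad S_2=\dots=S_K=2,\quad\sin\chi_k=-4^{k-K}\operatorname{sgn}\kappa_\sigma(\sigma_*)\quad(1\le k<K).$$
Then $y(0)=O(\epsilon)$.

The $k$-th pair has energy comparable to $2^{-k}\epsilon S_k$, and the modes of $V$ evolve only for a time $t=o(1)$. Hence $\sigma=\sigma_*+o(1)$. By \eqref{eq:slow} and \eqref{eq:drift}, up to errors $o(1)$ the angles $\theta_k$ and the actions $S_2,\dots,S_{K-1}$ are constant, while
$$\frac{S_1}2=\frac S2-\alpha\epsilon\tau,\qquad\frac{S_K}{2^K}=\frac2{2^K}+\alpha\epsilon\tau,\qquad\alpha=\frac{p|\kappa_\sigma|(\sigma_*)}{8\cdot4^K}>0.$$
Take $T=S/(4\alpha)$. These formulas keep $x$ inside the region of Step 2, so by continuity they hold up to $\tau=T/\epsilon$. At that time the last pair has energy $\gtrsim S\epsilon$ at frequency $\sim2^K\Lambda$. Initially the $\dot\HH^s$ norm of $U$ is dominated by the first pair, by the choice of $S$. Undoing the scaling finishes the proof.
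\end{proof}

When $\Lambda\epsilon^2\to\infty$, rounding the $\lambda_k^\pm$ to integers only adds a constant of size $o(1)$ to $h$. It can be treated as part of $\upsilon$, so the proof also applies on the torus and to the string.

\begin{proof}[Proof of Theorem \ref{thm:inflation}]
For (a), band-limited data $V$ are dense. Choose $\Lambda$ so that $S\epsilon\Lambda^{2s}=2^{-Ks}$. Then $\Lambda\epsilon^2\to\infty$ precisely because $s<1/4$. So $\norm U_{\HH^s}^2\lesssim2^{-Ks}$ and $t_1\to0$, while the squared norm at time $t_1$ is $\gtrsim2^{Ks}$. Take $K$ large and then $\epsilon$ small.

For (b), let $\mathcal F_{M,\bar\sigma}$ be the set of data which have a solution on $[0,1/M]$ with $\HH^s$ norm at most $M$ and $\sigma\le\bar\sigma$. Since $s>0$, Lemma \ref{lem:compact} in $\HH^0$ and Fatou's lemma show that this set is closed in $\HH^s$. It has no interior point in $\mathcal U$, because the data in (a) are band-limited and so have only one solution. Take the union over integer $M$ and rational $\bar\sigma<b$.

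For (c), take $V=0$, $\Lambda=1$ and $K$ large. The parameter $\epsilon$ of Proposition \ref{prop:cascade} is then comparable to the square of the norm of the data.
\end{proof}

\section{Non-Uniqueness}\label{sec:nonunique}

\subsection{The Data}
Since $p$ is not affine, we can fix $\sigma_*\in(0,b)$ at which $\kappa$ and $\kappa_\sigma$ are both nonzero. A subscript $*$ denotes evaluation at $\sigma_*$, and $\varsigma=\operatorname{sgn}\kappa_*$. Put
$$\Lambda_k=2^{100^k},\qquad\gamma_k=2^{k^3},\qquad\delta_k=\gamma_k/\Lambda_k,\qquad t_k=1/\gamma_{k-1}.$$
We use blocks $k_0\le k\le K$, where $k_0$ is large and fixed. All estimates will be uniform in $K$. Block $k$ consists of a pump, a detector and a reference mode, with frequencies
$$\lambda_\rP=\Lambda_k+\varsigma\gamma_k/2,\qquad\lambda_\rD=\Lambda_k,\qquad\lambda_\rR=\lambda_\rP+\Lambda_{k-1}.$$
We describe them by $a_j=|\kappa_*|I_j/(2\gamma_k)$ and
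$$\alpha_j=\varsigma(\vartheta_j-2\Lambda_k\tau)\quad(j=\rP,\rD),\qquad\alpha_\rR=\varsigma(\vartheta_\rR-2(\Lambda_k+\Lambda_{k-1})\tau).$$
We also put
$$x=\alpha_\rD-\alpha_\rP-\pi/2,\qquad B=a_\rP e^{i\alpha_\rP}+a_\rD e^{i\alpha_\rD}.$$
The initial values $(u_j(0),u_j'(0))$ are defined by \eqref{eq:polar}, with $p=p_*$ and
$$a_\rP=a_\rR=1,\qquad\alpha_\rP=\alpha_\rR=0,\qquad a_\rD=\Lambda_{k+1}^{-3},\qquad x=x_k\in[-1,1].$$
The numbers $x_k$ are parameters. We also allow the initial velocity of the last detector to be reversed, which replaces $x_K$ by $-\pi-x_K$.

On $\mathbb R^n$, mode $j$ of block $k$ has data $(u_j(0),u_j'(0))\varphi_j$, where $\varphi_j$ is a fixed real unit vector in $L^2$ with Fourier support in $||\xi|-\lambda_j|\le e^{-\Lambda_{k+1}}$. By $u_j(t)$ we mean the solution of the scalar equation at the central frequency $\lambda_j$. By Gronwall's inequality it describes the whole shell for $t\le1$, up to a relative error $e^{C\Lambda_k-\Lambda_{k+1}}$. Finally we add a background with zero velocity: a multiple of a fixed function with frequencies in $[1,2]$, chosen so that $\sigma(0)=\sigma_*$.

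Block $k$ has energy comparable to $\delta_k$, so the data are uniformly bounded in $\HH^s$ for every $s<1/2$. By Proposition \ref{prop:apriori}(a), the solutions exist on a common interval $[0,T]$, are uniformly bounded there in these spaces, and $\sigma$ is uniformly $C^{1/2}$. The weight $\min(1,\lambda/\Lambda_k)^2$ shows that the blocks with index at least $k$ have total energy $O(\delta_k)$ on $[0,T]$. In particular $\int I_j\,dj\lesssim\gamma_k$ over the background and the blocks up to $k$.

\subsection{Coordinates at Level $k$}
Fix $k$, and write $\gamma=\gamma_k$ and $\delta=\delta_{k+1}$. We use three conventions:
\begin{itemize}
\item $\EE$ denotes any quantity which is $O(\gamma^{-c})$ for some absolute constant $c>0$;
\item $\NN$ denotes any quantity which is $O(\Lambda_{k+1}^{-9/4})$;
\item $A_1\lessapprox A_2$ means $A_1\le\gamma^{o(1)}A_2$ as $k\to\infty$.
\end{itemize}
Since $\gamma_{k\pm2}=\gamma^{1+o(1)}$, factors such as $\gamma t_{k-1}$ are absorbed by $\EE$. Also $\Lambda_{k-1}$ exceeds every fixed power of $\gamma$, and $e^{-\gamma t_k/2}=\NN$.

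Let $u_H$ be the part of $u$ in the blocks above $k$, and let $X=\norm{\nabla u_H}_{L^2}^2$ and $\sigma_L=\sigma-X$. Define
$$J=p(\sigma_L)\Big(\norm{u_H'}_{L^2}^2+\int_{\sigma_L}^\sigma m\Big),\qquad m^\sharp=m-\kappa p^{-2}J(0),\qquad g=m(\sigma)-m^\sharp(\sigma_L).$$
Then $X$, $J$ and $g$ are $O(\delta)$. The remaining modes solve \eqref{eq:forced} with $m^\sharp$ and $\sigma_L$ in place of $m$ and $\sigma$. We use the polar coordinates and the time $\tau$ of this system, with $p^\sharp=(m^\sharp)^{-1/2}$ and $\kappa^\sharp=p^\sharp_\sigma$. \emph{From now on the variables of block $k$ are always taken in these coordinates.} At $\tau=0$, the $\log a_j$ and $\alpha_j$ differ from the values prescribed above by $O(\delta)$.

The next lemma, proved in Subsection \ref{app:force}, identifies the effective part of the force. It is the only place where $\kappa_\sigma$ enters.

\begin{lemma}\label{lem:force}
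Let $\beta=-\kappa_\sigma p^{-3}$. For $\tau\le t_k$ we have $g=\beta(\sigma_L)X^2+g_1+g_2$, where $|g_1|+\gamma^{-1}|\dot g_1|\lessapprox\delta^2$ and
$$\Big|\int_0^\tau\Psi g_2\Big|\lesssim|\Psi(\tau)|\frac{\delta^2}{\gamma_{k+1}}+\NN\qquad\text{whenever }\norm\Psi_{C^{3/2}}\le\Lambda_k^{10}.$$
\end{lemma}

Call the modes of the background and of the blocks below $k$ the \emph{lower modes}, ignoring those which vanish identically. Let $\xi$ be the vector, with the supremum norm, whose components are $\sigma_L$ together with $\log(I_j/I_j(0))$ and $\vartheta_j-2\lambda_j\tau$ for the lower modes and for $j=\rP,\rD,\rR$. Up to an error $\NN$, the three shells of block $k$ contribute $\sum I_j\sin\vartheta_j$ to $Y$.

Expand the products in \eqref{eq:system} into sines and cosines of $\vartheta_l\pm\vartheta_j$. We call the following terms \emph{slow}:
\begin{itemize}
\item those which involve only lower modes;
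\item those with the angle $\vartheta_l-\vartheta_j$, where $j,l\in\{\rP,\rD\}$ or $j=l=\rR$.
\end{itemize}
Every other term without $g$ oscillates in $\tau$, at fixed $\xi$, with frequency at least $\Lambda_{k-1}$. Integrating these terms explicitly, we can write
$$\dot\xi=V(\xi,\tau)+\partial_\tau G(\xi,\tau)+W(\xi,\tau)g+\NN.$$
Here $V$ is the sum of the slow terms, and $G$ and its first two derivatives in $\xi$ are $O(\gamma/\Lambda_{k-1})$. These bounds hold on the convex set where $\int I_j\,dj\lesssim\gamma$. Therefore
\begin{equation}\label{eq:nf}
\frac d{d\tau}(\xi-G)=V+V_1+\Psi g+\NN,\qquad|V_1|+|\partial_\xi V_1|=\EE,\qquad\Psi=(1-\partial_\xi G)W=W+\Lambda_k\EE.
\end{equation}
As $g$ is $C^{1/2}$ with norm $O(\gamma)$, the equations \eqref{eq:system} show that $\Psi(\xi(\tau),\tau)$ has $C^{3/2}$ norm $O(\Lambda_k^4)$. So Lemma \ref{lem:force} applies to its components.

\subsection{The Dynamics of One Block}
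We say that block $k$ is \emph{quiet} on an interval if $|x|\le1/2$ there.

\begin{lemma}\label{lem:block}
The following statements hold for $0\le\tau\le4t_{k-1}$.
\begin{enumerate}
\item[(i)] Each of $a_\rP+a_\rD$, $a_\rR$ and $|B|^2+2a_\rD$ equals $1+\EE$, and $\alpha_\rR=\EE$. Both $B$ and $\log a_\rD$ are within $\EE$ of functions with Lipschitz constant $O(\gamma)$.
\item[(ii)] Suppose that the block is quiet on $[0,\tau_0]$. On that interval $a_\rD\lesssim\Lambda_{k+1}^{-3}$, $\alpha_\rP=\EE$, $B=1+\EE$ and $|x(\tau)|\lesssim\EE+e^{-\gamma(\tau_0-\tau)/2}$. Moreover, $x$ cannot pass there from $\pm1/3$ to $0$.
\item[(iii)] Suppose that $\operatorname{dist}(x(\tau_0),2\pi\mathbb Z)\ge1/2$ for some $\tau_0\le2t_k$. Then $a_\rD\ge c$ at some time $\tau\le Ct_k$, with $c,C>0$ independent of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
On this interval $\kappa^\sharp(\sigma_L)=\kappa_*+\EE$, by the $C^{1/2}$ bound on $\sigma$, and $\Psi g=O(\Lambda_k\delta)=\EE$. We replace $\xi$ by $\xi-G$, which changes each component by $\EE$. By \eqref{eq:nf}, up to errors $\gamma\EE$ we have $\dot a_\rR=0$, $\dot\alpha_\rR=\gamma(1-a_\rR)$, and, for $j\in\{\rP,\rD\}$,
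\begin{equation}\label{eq:block}
\frac{\dot a_j}{a_j}=\gamma\sum_{l=\rP,\rD}a_l\sin(\alpha_l-\alpha_j),\qquad\dot\alpha_j=\gamma\mathbf 1_{j=\rP}-\gamma\sum_{l=\rP,\rD}a_l\cos(\alpha_l-\alpha_j).
\end{equation}
With $b_j=a_je^{i\alpha_j}$, the system \eqref{eq:block} gives $\dot a_j=\gamma\Im(B\bar b_j)$ and $\dot B=i\gamma(b_\rP-(a_\rP+a_\rD)B)$. It therefore conserves $a_\rP+a_\rD$ and $|B|^2+2a_\rD$. Integrating the errors proves (i).

From \eqref{eq:block} and (i) we now get
$$\dot x=\gamma(\sin x+O(a_\rD)+\EE),\qquad\dot a_\rD/a_\rD=-\gamma(a_\rP\cos x+\EE),\qquad\dot\alpha_\rP=\gamma(O(a_\rD)+\EE).$$
While the block is quiet, $a_\rD$ grows by at most a factor $1+\EE$. Hence $\dot x=\gamma(\sin x+\EE)$, and $|x|$ grows at the rate at least $\gamma/2$ once it exceeds a quantity $\EE$. This gives (ii).

For (iii), suppose that $a_\rD$ stays below a small constant $c$. Within a time $O(1/\gamma)$ after $\tau_0$, the angle $x$ comes within $1/2$ of $\pi$ modulo $2\pi$, and it remains there. From then on $\log a_\rD$ increases at the rate at least $\gamma/2$. It starts from a value at least $-3\log\Lambda_{k+1}-C\gamma t_k$, and $\log\Lambda_{k+1}\le\gamma t_k$. So $a_\rD$ reaches $c$ by the time $Ct_k$.
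\end{proof}

\begin{lemma}\label{lem:shoot}
For each $K$ there are parameters $x_{k_0},\dots,x_K$ such that every block $k$ is quiet on $[0,2t_{k-1}]$.
\end{lemma}

\begin{proof}
Let $A_k^\pm$ be the set of parameters for which there is $\tau\le2t_{k-1}$ such that, in block $k$, $\pm x(\tau)>1/3$ and $\pm x>-1/3$ on $[0,\tau]$. These two subsets of the cube are open and disjoint, and they contain the faces $x_k=\pm1$ respectively. Apply the Poincar\'e--Miranda theorem to the functions
$$\operatorname{dist}(\cdot,(A_k^+)^c)-\operatorname{dist}(\cdot,(A_k^-)^c).$$
It gives a point which lies in none of the sets $A_k^\pm$. If block $k$ were not quiet at this point, consider the first time at which $|x|\ge1/2$. The last assertion of Lemma \ref{lem:block}(ii) would place the point in $A_k^+$ or $A_k^-$.
\end{proof}

\subsection{Transmission Between Blocks}
Let $u$ be the solution given by Lemma \ref{lem:shoot}. Let $\tilde u$ be the solution obtained by reversing the initial velocity of the last detector.

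\begin{proposition}\label{prop:transmit}
Let $k_0\le k<K$. If block $k$ of $\tilde u$ is quiet on $[0,2t_k]$, then
$$\int_0^{t_k}e^{-\gamma_k\tau}\,\tilde a_\rD\,d\tau=\frac\EE{\gamma_k},$$
where $\tilde a_\rD$ is the detector of block $k+1$ of $\tilde u$.
\end{proposition}

\begin{proof}
The two solutions have the same $J(0)$. So at level $k$ they have the same function $m^\sharp$ and the same initial values, and they satisfy \eqref{eq:nf} with different forces $g$ and $\tilde g$. In this proof $\Delta$ denotes the difference between the two solutions at equal values of their times $\tau\in[0,t_k]$.

By Lemma \ref{lem:block}(ii), for both solutions $x$, $\alpha_\rP$ and $a_\rP-1$ are $\EE$ on this interval, and $I_\rD=\NN$. We may therefore delete the detector from $Y$ before deriving \eqref{eq:nf}. Its angle then appears in no equation except its own.

Put $\mu=\Lambda_k\delta^2/\gamma$, and note that $\NN=\EE\mu$. By Lemma \ref{lem:force}, for either solution and each component of $\Psi$,
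\begin{equation}\label{eq:primitive}
\Big|\int_0^\tau\Psi g\Big|\lessapprox\frac{\norm\Psi_{L^\infty}}{\Lambda_k}\mu+\NN.
\end{equation}

\emph{Step 1: The variables other than the detector.} Let $d_0$ be the supremum on $[0,t_k]$ of the differences of $\sigma_L$ and of the lower components of $\xi$. Let $d_1$ and $d_2$ be the corresponding suprema for $(\log a_\rP,\log a_\rR)$ and $(\alpha_\rP,\alpha_\rR)$. Put $d=d_0+d_1+d_2$.

In the first group, $V$ depends only on that group and has Lipschitz constant $O(\gamma_{k-1})=O(1/t_k)$. Also $W=O(\Lambda_{k-1})$ there, so $\Psi=\Lambda_k\EE$. In the second group $V=0$. In the third group the components of $V$ are multiples of $\kappa^\sharp(\sigma_L)I_j$. So \eqref{eq:nf}, \eqref{eq:primitive} and Gronwall's inequality give
$$d_0\le\EE(d+\mu),\qquad d_1\lessapprox\mu+\EE d,\qquad d_2\lessapprox d_0+d_1+\mu+\EE d.$$
Hence $d\lessapprox\mu$ and $d_0=\EE\mu$.

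\emph{Step 2: The detector.} Consider the combination $x+\log a_\rP$. Its slow derivative is
$$\gamma\Big[-1+\frac{\kappa^\sharp(\sigma_L)}{\kappa_*}a_\rP(1+\sin x)\Big].$$
By Step 1, the difference of this expression is $\gamma(1+\EE)\Delta(x+\log a_\rP)+\gamma\EE\mu$. The corresponding component of $W$ is
$$(p^\sharp)^2\big[\varsigma\lambda_\rD(1+\cos\vartheta_\rD)-\varsigma\lambda_\rP(1+\cos\vartheta_\rP)+\lambda_\rP\sin\vartheta_\rP\big].$$
Here $\vartheta_\rP=2\Lambda_k\tau+\EE$ and $\vartheta_\rD=\vartheta_\rP+\varsigma\pi/2+\EE$, so the sines cancel to leading order. Thus the corresponding component of $\Psi$ is
\begin{equation}\label{eq:Psi}
\Psi=-\varsigma p_*^2\Lambda_k\big(\cos(2\Lambda_k\tau)+\EE\big).
\end{equation}
Let $\zeta$ be the difference of $x+\log a_\rP$ after subtracting the corresponding component of $G$. Then $\zeta=(1+\EE)\Delta(x+\log a_\rP)+\EE\mu$, and \eqref{eq:nf} gives
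\begin{equation}\label{eq:zeta}
\dot\zeta=\gamma(1+\EE)\zeta+\gamma\EE\mu+\Delta(\Psi g),\qquad\zeta(0)=0,\qquad|\zeta(t_k)|\le1.
\end{equation}
Subtract from $\zeta$ the primitive of $\Delta(\Psi g)$, which is $\lessapprox\mu$ by \eqref{eq:primitive}, and integrate backwards from $t_k$. This gives $|\zeta|\lessapprox\mu+e^{-\gamma(t_k-\tau)/2}$. Now multiply \eqref{eq:zeta} by $e^{-\gamma\tau}$ and integrate over $[0,t_k]$. We obtain
$$\int_0^{t_k}e^{-\gamma\tau}\Delta(\Psi g)\,d\tau=\EE\mu.$$

Insert the decomposition of Lemma \ref{lem:force} for each solution. The term $g_2$ contributes $\NN$, because $e^{-\gamma t_k}\Psi(t_k)=\NN$. In the other two terms we use \eqref{eq:Psi}, whose error contributes $\EE\mu$. The term $g_1$ then contributes $\EE\mu$, after one integration by parts. Since $\beta(\sigma_L)=\beta_*+\EE$ and $\beta_*\ne0$, we are left with
\begin{equation}\label{eq:beat}
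\int_0^{t_k}e^{-\gamma\tau}\cos(2\Lambda_k\tau)\,(X^2-\tilde X^2)\,d\tau=\frac{\EE\delta^2}\gamma.
\end{equation}

\emph{Step 3: The beat.} The times of levels $k$ and $k+1$ satisfy $d\tau^{(k+1)}/d\tau^{(k)}=1+O(\delta)$, and $\Lambda_k\delta=\EE$. So \eqref{eq:beat} also holds with the time of level $k+1$, which we now use. Let $B$ refer to block $k+1$. By Lemma \ref{lem:block}(i) at that level,
$$X=\frac{p_*\delta}{|\kappa_*|}\Big[2+\Re\big(Be^{2i\varsigma\Lambda_{k+1}\tau}\big)+\cos\big(2(\Lambda_{k+1}+\Lambda_k)\tau\big)+\EE\Big].$$
The square of the bracket, multiplied by $\cos(2\Lambda_k\tau)$, equals $\frac12\Re B+\EE$ plus terms which oscillate with frequency at least $2\Lambda_k$. The coefficients of those terms are within $\EE$ of functions with Lipschitz constant $O(\gamma_{k+1})$. Integrating them by parts, we deduce from \eqref{eq:beat} that
$$\int_0^{t_k}e^{-\gamma\tau}\Re(B-\tilde B)\,d\tau=\frac\EE\gamma.$$
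Block $k+1$ of $u$ is quiet on $[0,2t_k]$, so $B=1+\EE$. For $\tilde u$, Lemma \ref{lem:block}(i) gives
$$1-\Re\tilde B\ge\tfrac12(1-|\tilde B|^2)=\tilde a_\rD+\EE.$$
Since $\tilde a_\rD\ge0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonunique}]
We claim that for each $k_0\le k\le K$, the detector of block $k$ of $\tilde u$ reaches $\tilde a_\rD\ge c$ at some time $\tau\le Ct_k$. For $k=K$ this follows from Lemma \ref{lem:block}(iii) with $\tau_0=0$.

Suppose that the claim holds for $k+1$. By Lemma \ref{lem:block}(i), that detector stays above $c/2$ for a time comparable to $1/\gamma_{k+1}$. This happens before a time $O(t_{k+1})=O(1/\gamma_k)$. So the integral in Proposition \ref{prop:transmit} is $\gtrsim1/\gamma_{k+1}=\gamma_k^{-1-o(1)}$. For large $k_0$ this is incompatible with the bound $\EE/\gamma_k$. Hence block $k$ of $\tilde u$ is not quiet on $[0,2t_k]$. It starts with $|x|\le1/2$, so Lemma \ref{lem:block}(iii) applies at its exit time. This proves the claim by downward induction.

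Thus, in the original time variable, the energy of $\tilde u$ in the $k$-th detector shell is $\gtrsim\delta_k$ at some time $t\le C't_k$. The energy of $u$ in that shell is $O(\delta_k\Lambda_{k+1}^{-3})$ for all $t\le C't_k$, by Lemma \ref{lem:block}(ii).

Now let $K\to\infty$ along a subsequence on which each parameter $x_k$ converges. The data of $u$ and $\tilde u$ converge to the same limit in $\HH^s$ for every $s<1/2$. By the uniform bounds and Lemma \ref{lem:compact}, along a further subsequence both solutions converge in all the spaces $C([0,T],\HH^s)$, $s<1/2$. The limits conserve energy. The two bounds on each detector shell pass to the limit, so the limits differ on $[0,C't_k]$ for every large $k$.

Finally, if $\sigma_*$ can be taken arbitrarily small, then the data are small in $\HH^s$ once $\sigma_*$ is small and $k_0$ is large.
\end{proof}

\section{Appendix}\label{sec:app}

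\subsection{Proof of (\ref{eq:drift})}\label{app:drift}
At $y=0$, and omitting the term $\epsilon\upsilon$, we have $Y=D_*\sum\sin\Theta_l$ and $C_k=D_*\cos\Theta_k$. By \eqref{eq:pairs},
$$w^{\theta_l}=0,\quad w^{\psi_l}=-\kappa\partial^{-1}(Y\sin\Theta_l),\quad w^{D_l}=\kappa S_l\partial^{-1}(Y\cos\Theta_l),\quad w^\sigma=-p\partial^{-1}Y.$$
Also $\av{h^{\theta_k}}=\omega_k$ and $\av{h^{S_k}}=0$.

For the angle we find
$$f_1^{\theta_k}-\omega_k=\kappa^2\av{Y\cos\Theta_k\;\partial^{-1}(Y\sin\Theta_k)}=-\frac{\kappa^2}2\sum_{r\ne0}\frac{|G_r|^2}r,$$
where $G_r$ are the Fourier coefficients of $Ye^{i\Theta_k}$. We have $|G_r|=D_*/2$ if $r=2^k\pm2^l$ for some $l$, and $G_r=0$ otherwise. So this expression depends only on $\sigma$.

For the action we must differentiate $\kappa YC_k$ in the direction $w$. At $\psi=0$, $C_l$ and $Y_l$ do not depend on $S_l$, and the derivative of $C_l+iY_l$ in the direction $w$ is
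$$e^{i\Theta_l}(w^{D_l}+iS_lw^{\psi_l})=\kappa S_le^{i\Theta_l}\partial^{-1}(Ye^{-i\Theta_l}).$$
This is a combination of the functions $e^{\pm i\Theta_j}$ with real coefficients. So the variation of $C_l$ is a combination of the $\cos\Theta_j$, and that of $Y_l$ is a combination of the $\sin\Theta_j$. Since $\av{\sin\Theta_j\cos\Theta_l}=0$, neither contributes.

Only the variation of $\kappa$ remains. With $P=\partial^{-1}Y=-D_*\sum2^{-l}\cos\Theta_l$,
$$f_1^{S_k}=-p\kappa_\sigma D_*\av{YP\cos\Theta_k}=-p\kappa_\sigma D_*2^{k-1}\av{P^2\sin\Theta_k}.$$
The only resonances are $2^{k-1}+2^{k-1}=2^k$ and $2^{k+1}-2^k=2^k$. They give
$$\av{P^2\sin\Theta_k}=D_*^24^{-k}\big(\sin\chi_{k-1}-\tfrac14\sin\chi_k\big),$$
and \eqref{eq:drift} follows.\qed

\subsection{Proof of Lemma \ref{lem:force}}\label{app:force}
Here $m$, $p$, $\kappa$ and $\beta$ are evaluated at $\sigma_L$ unless an argument is shown. Put
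$$Z=\norm{u_H'}_{L^2}^2,\qquad\varrho=\norm{u_H}_{L^2}^2,\qquad h=J/p,\qquad f=m(\sigma)-m(\sigma_L).$$
The equation gives $Z'=-m(\sigma)X'$ and $\frac12\varrho''=Z-m(\sigma)X$. The first identity implies $h'=f\sigma_L'$. By the second identity and Taylor's formula,
$$h-\tfrac12\varrho''=2mX+\tfrac32m_\sigma X^2+O(\delta^3),\qquad f=m_\sigma X+\tfrac12m_{\sigma\sigma}X^2+O(\delta^3).$$
We eliminate the term linear in $X$. Since $m_\sigma/(2m)=-\kappa/p$ and $\frac12m_{\sigma\sigma}-3m_\sigma^2/(4m)=\beta$, we get
$$f=-\frac\kappa{p^2}J+\frac\kappa{2p}\varrho''+\beta X^2+O(\delta^3),\qquad J'=\sigma_L'\Big(\frac\kappa2\varrho''+p\beta X^2+O(\delta^3)\Big).$$
Now $g=f+\kappa p^{-2}J(0)$ and $|\sigma_L'|\lesssim\gamma$. Hence $g=\beta X^2+g_1+g_2$ with
$$g_1=-\frac\kappa{p^2}\int_0^tp\beta X^2\sigma_L'\,dt,\qquad g_2=\frac\kappa{2p}\varrho''-\frac\kappa{p^2}\int_0^t\frac\kappa2\sigma_L'\varrho''\,dt+O(\gamma\delta^3).$$
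The bounds on $g_1$ follow from $\gamma t_k\lessapprox1$.

For $g_2$, we have $\varrho\lesssim\delta\Lambda_{k+1}^{-2}$ and $|\varrho'|\lesssim\delta\Lambda_{k+1}^{-1}=\delta^2/\gamma_{k+1}$. Also $\varrho'(0)=O(\Lambda_{k+2}^{-3})$, because only the detectors have nonzero initial velocity. Mollify a function $\Phi$ at the scale $\Lambda_{k+1}^{-1}$, and integrate the smooth part by parts. This gives the first of the bounds
\begin{align*}
\Big|\int_0^t\Phi\varrho'\,dt\Big|&\lesssim\norm\Phi_{C^{1/2}}\,\delta\Lambda_{k+1}^{-3/2},\\
\Big|\int_0^t\Phi\varrho''\,dt-\Phi(t)\varrho'(t)\Big|&\lesssim\norm\Phi_{C^{3/2}}\,\delta\Lambda_{k+1}^{-3/2},
\end{align*}
and the second follows by one more integration by parts. The right-hand sides are $\NN$ even after multiplication by a total factor $\Lambda_k^{20}$, which includes the norm of $\Phi$.

Since $m(\sigma(t))$ is uniformly $C^{1/2}$, we have $\norm{\sigma_L'}_{C^{3/2}}\lesssim\Lambda_k^3$. The second bound therefore lets us replace the inner integral in $g_2$ by $\frac\kappa2\sigma_L'\varrho'$. After multiplying by $\Psi\,d\tau=\Psi\,dt/p^\sharp$ and integrating, this term is $\NN$ by the first bound. The term $\kappa\varrho''/(2p)$ gives the stated boundary term and an error $\NN$, by the second bound. The remaining term $O(\gamma\delta^3)$ also contributes $\NN$.\qed

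\end{document}
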